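\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\,\llcorner\,}

\begin{document}

\title{Shocks and the Chern-Gauss-Bonnet formula for the $\sigma_k$-Loewner-Nirenberg problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $k\geq 2$, solutions to the $\sigma_k$-Loewner-Nirenberg problem are constructed as limits of smooth solutions to regularised equations, and in general they are only Lipschitz. We study the curvature that concentrates in this limit, on any Riemannian manifold and for all $2\leq k\leq n$. We show that it is carried by the $(n-1)$-rectifiable set on which the solution is not differentiable, and we compute its $(n-1)$-dimensional density. For $k=2$ this determines the limit completely: the $\sigma_2$-curvature measure is the prescribed constant minus $\frac{n-1}{12}$ times the cube of the jump of the gradient. As a consequence, the $\sigma_2$-Loewner-Nirenberg metric $g$ of every compact four-manifold with boundary satisfies
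\[
8\pi^2\chi(M)=\frac14\int_M|W|^2+6\widetilde V(g)-\int_J|[du]|_g^3\,d\HH^3_g,
\]
where $\widetilde V$ is the renormalised volume and $J$ is the jump set. This extends a theorem of Graham \& Gursky, which assumes smoothness. We also find the optimal rate at which second derivative estimates degenerate as the regularisation is removed.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

By the work of Loewner \& Nirenberg \cite{LN74} and Aviles \& McOwen \cite{AM88}, the interior of a compact Riemannian manifold $(M^n,g_0)$ with boundary, $n\geq3$, carries a complete conformal metric of constant negative scalar curvature. The fully nonlinear version of this problem concerns the Schouten tensor $A_g=\frac1{n-2}(\operatorname{Ric}_g-\frac{R_g}{2(n-1)}g)$. For $g=e^{2u}g_0$ one has
\begin{equation}\label{B}
B_u:=-A_g=\nabla^2u-du\otimes du+\tfrac12|du|^2g_0-A_{g_0},
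\end{equation}
where derivatives and norms refer to $g_0$. Throughout the paper we assume that
\begin{align}
&\Gamma\subset\R^n\text{ is an open convex symmetric cone},\quad \Gamma_n^+\subseteq\Gamma\subseteq\Gamma_1^+,\label{a1}\\
&f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)\text{ is symmetric, concave and homogeneous of degree one},\label{a2}\\
&f>0\text{ and }f_{\lambda_i}>0\text{ in }\Gamma,\quad f=0\text{ on }\partial\Gamma,\quad f(e)=1,\label{a3}\\
&(1,0,\dots,0)\in\partial\Gamma.\label{a4}
\end{align}
Here $e=(1,\dots,1)$ and $\Gamma_k^+=\{\sigma_1>0,\dots,\sigma_k>0\}$, where $\sigma_i$ is the $i$'th elementary symmetric polynomial. The equation is
\begin{equation}\label{eq}
f(\lambda)=\tfrac12,\qquad \lambda=\lambda(-g^{-1}A_g)\in\Gamma,
\end{equation}
and in the Loewner-Nirenberg problem it is coupled with the condition
\begin{equation}\label{bc}
u+\log d\to0\quad\text{as }d:=\operatorname{dist}_{g_0}(\cdot,\partial M)\to0 .
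\end{equation}
The main examples are $f=\binom nk^{-1/k}\sigma_k^{1/k}$ and $\Gamma=\Gamma_k^+$ with $2\leq k\leq n$. Writing $\sigma_k[g]=\sigma_k(\lambda(-g^{-1}A_g))$, equation \eqref{eq} then reads $\sigma_k[g]=c_{n,k}:=2^{-k}\binom nk$.\medskip

Gonz\'alez, Li \& Nguyen \cite{GLN18} solved this problem uniquely on smooth bounded Euclidean domains, and Duncan \& Nguyen \cite{DN23,DN25} solved it on every compact manifold with boundary when $k\leq\frac n2$. These are locally Lipschitz viscosity solutions, and they need not be differentiable \cite{LN21,LNX23}. The case $k=\frac n2$ is singled out in \cite{DN25} because of its link with the Chern-Gauss-Bonnet formula. Using this link requires integrating the curvature, and a viscosity solution gives no direct information about such integrals. This leads to the following question.\medskip

\noindent\textbf{Question:} \textit{How much $\sigma_k$-curvature do the singularities of a solution carry, and what form does the Chern-Gauss-Bonnet formula take in their presence?}\medskip

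To describe our results, we recall the regularisation of Gursky \& Viaclovsky \cite{GV03}:
\begin{equation}\label{reg}
f\big(\lambda+\ep\sigma_1(\lambda)e\big)=\tfrac12(1+n\ep),\qquad\lambda+\ep\sigma_1(\lambda)e\in\Gamma,\qquad\lambda=\lambda(-g^{-1}A_g).
\end{equation}
The parameter $\tau$ of \cite{DN25} is $1/(1+\ep)$.

\begin{defn}\label{vv}
Let $(\Omega,g_0)$ be a smooth Riemannian manifold without boundary. We call $u$, or $g=e^{2u}g_0$, a \textit{vanishing viscosity solution} to \eqref{eq} if there are smooth solutions $g_j=e^{2u_j}g_0$ to \eqref{reg}, with $\ep=\ep_j\in(0,1]$ tending to zero, such that $u_j\to u$ locally uniformly and $|du_j|$ is locally uniformly bounded.
\end{defn}

The solutions of \cite{DN23,DN25} are constructed in this way, with $\Omega=M\backslash\partial M$. By uniqueness, the solutions of \cite{GLN18} on smooth bounded domains are also of this kind, and so are the solutions on closed manifolds obtained in \cite{LN21}.

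\begin{defn}
Let $N$ be the set of points at which $u$ is not differentiable. A point $x\in N$ is a \textit{shock point} if there are covectors $\xi_+\neq\xi_-$ such that, in local coordinates,
\[
u(x+y)=u(x)+\max\{\xi_+\cdot y,\ \xi_-\cdot y\}+o(|y|).
\]
We write $J$ for the set of shock points and $[du]=\xi_+-\xi_-$.
\end{defn}

Our first result holds for all $(f,\Gamma)$.

\begin{thm}\label{TA}
Suppose $(f,\Gamma)$ satisfies \eqref{a1}--\eqref{a4} and let $u$ be a vanishing viscosity solution to \eqref{eq}. Then:
\begin{enumerate}[(i)]
\item $\ep_j|\nabla^2u_j|$ is locally uniformly bounded.
\item $du\in BV_{\mathrm{loc}}$, the set $N$ is countably $\HH^{n-1}$-rectifiable, and $\HH^{n-1}(N\backslash J)=0$.
\item If $x\notin N$ and $x_j\to x$, then $du_j(x_j)\to du(x)$ and $\ep_j|\nabla^2u_j(x_j)|\to0$. In particular, if $u$ is differentiable everywhere then it is $C^1$.
\end{enumerate}
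\end{thm}

At a shock point, write $\xi_\pm=\xi^\top+t_\pm\nu$, where $\nu$ is a unit covector, $\xi^\top\perp\nu$ and $t_-<t_+$. We show in Lemma \ref{lusin} that, up to an $\HH^{n-1}$-null set, $J$ is a countable union of subsets of $C^1$ hypersurfaces on which $\xi^\top$ and $\nu$ are restrictions of $C^1$ fields (for a suitable labelling of $\xi_\pm$). Hence at almost every $x\in J$ we may define, for $t\in\R$ and $X,Y\in\ker\nu$,
\begin{equation}\label{Bt}
\begin{split}
B(t)(X,Y)={}&(\nabla_X\xi^\top+t\nabla_X\nu)(Y)-\xi^\top(X)\xi^\top(Y)\\
&+\tfrac12(|\xi^\top|^2+t^2)g_0(X,Y)-A_{g_0}(X,Y).
\end{split}
\end{equation}
If $J$ and $u|_J$ are smooth, this is the tangential part of $B_w$ for any smooth $w$ which equals $u$ on $J$ and has normal derivative $t$. For a bilinear form $S$ we define $\sigma_i(S)$ by $\det(I+zg_0^{-1}S)=\sum_iz^i\sigma_i(S)$.\medskip

Our main result is as follows.

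\begin{thm}\label{TB}
Let $2\leq k\leq n$ and let $g=e^{2u}g_0$ be a vanishing viscosity solution to $\sigma_k[g]=c_{n,k}$. Then the measures $\sigma_k[g_j]\,dV_{g_j}$ are locally bounded, and each of their subsequential weak limits has the form
\begin{equation}\label{main}
c_{n,k}\,dV_g+e^{(n-2k)u}\bigg(\int_{t_-}^{t_+}\sigma_{k-1}(B(t))\,dt\bigg)\HH^{n-1}\res J+\mathcal R,
\end{equation}
where $\mathcal R$ is carried by an $\HH^{n-1}$-null subset of $N$. At almost every point of $J$,
\begin{equation}\label{ends}
\sigma_{k-1}(B(t_+))=\sigma_{k-1}(B(t_-))=0.
\end{equation}
Moreover, if $U\Subset\Omega$ is open and $\HH^{n-1}(N\cap U)>0$, then
\begin{equation}\label{sharp}
\liminf_{j\to\infty}\int_U\big|\sigma_k[g_j]-c_{n,k}\big|\,dV_{g_j}>0\quad\text{and}\quad\liminf_{j\to\infty}\ \ep_j\sup_U|\nabla^2u_j|>0.
\end{equation}
\end{thm}

Thus the rate in Theorem \ref{TA}(i) is optimal for every $k\geq2$. When $k=2$ there is no remainder, and the density is universal.

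\begin{thm}\label{TC}
Let $k=2$ in Theorem \ref{TB}. Then, along the whole sequence,
\begin{align}
\sigma_2[g_j]\,dV_{g_j}&\rightharpoonup c_{n,2}\,dV_g-\frac{n-1}{12}\,|[du]|_g^3\ \HH_g^{n-1}\res J,\label{k2}\\
\ep_jR_{g_j}^2\,dV_{g_j}&\rightharpoonup\frac{(n-1)^2}{3}\,|[du]|_g^3\ \HH_g^{n-1}\res J.\label{diss}
\end{align}
\end{thm}

Formula \eqref{diss} resembles the entropy dissipation in Burgers' equation, which is cubic in the strength of a shock; this explains our terminology. In dimension four, $\sigma_2[g]\,dV_g$ makes sense as a distribution for any Lipschitz conformal metric (see Lemma \ref{div}), and \eqref{k2} identifies this distribution. So in dimension four a vanishing viscosity solution solves its equation in the sense of distributions exactly when $\HH^3(N)=0$.\medskip

We now turn to the Chern-Gauss-Bonnet formula. By \cite{DN25}, every compact four-manifold with boundary carries a metric as in the next theorem.

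\begin{thm}\label{TD}
Let $(M^4,g_0)$ be compact with smooth non-empty boundary, and let $g=e^{2u}g_0$ be a vanishing viscosity solution to $\sigma_2[g]=\frac32$ in $M\backslash\partial M$ satisfying \eqref{bc}. Then the quantity
\[
\mathcal S(g)=\int_J|[du]|_g^3\,d\HH_g^3
\]
is finite, there is an expansion $\operatorname{Vol}_g(\{d>r\})=v_0r^{-3}+v_1r^{-2}+v_2r^{-1}+V+o(1)$ as $r\to0$, and
\begin{equation}\label{CGB}
8\pi^2\chi(M)=\frac14\int_M|W_{g_0}|^2\,dV_{g_0}+6\widetilde V(g)-\mathcal S(g),\qquad\widetilde V(g):=V+\frac16\int_{\partial M}\mathcal B .
\end{equation}
Here $W$ is the Weyl tensor and $\mathcal B$ is the local boundary term of Graham \& Gursky \cite{GG21}, whose definition is recalled in Section \ref{s42}. In particular, $\widetilde V(g)$ does not depend on the choice of $g_0$ in its conformal class, and
\[
6\widetilde V(g)\geq8\pi^2\chi(M)-\frac14\int_M|W_{g_0}|^2\,dV_{g_0},
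\]
with equality if and only if $\HH^3(N)=0$.
\end{thm}

\begin{rmk}
The last term in \eqref{CGB} cannot be omitted. On the annulus $\{a<|x|<b\}\subset\R^4$, Li \& Nguyen \cite{LN21} showed that $N$ is the sphere of radius $\sqrt{ab}$, across which $\partial_{|x|}u$ jumps by $2/\sqrt{ab}$. Hence $\mathcal S=16\pi^2$ and $\widetilde V=\frac{8\pi^2}3$, whereas the formula for smooth solutions would give $\widetilde V=0$.
\end{rmk}

We next compare these statements with earlier work. Graham \& Gursky \cite{GG21} proved \eqref{CGB}, with $\mathcal S=0$, for solutions that are smooth in the interior and polyhomogeneous at the boundary. Their result extends Anderson's formula \cite{And01} for Poincar\'e-Einstein metrics. Smooth solutions exist in conformal classes close to a Poincar\'e-Einstein one (Mazzeo \& Pacard \cite{MP03}) and on convex domains (W.~Wu \cite{Wu26}), but in general there are topological obstructions (Li, Nguyen \& Xiong \cite{LNX23}, Fang \& Gursky \cite{FG26}).\medskip

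Concerning the singular set, J.~Wu \cite{Wu24} proved smoothness away from a set of measure zero when $k=n$, and when $k>\frac n2$ in the Euclidean case. The work closest to Theorem \ref{TB} is that of Duncan \& Nguyen \cite{DN26}. They consider conformally flat solutions under the assumption that the singular set is a smooth hypersurface, that the solution is $C^1$ up to it from each side, and that its trace is $C^2$. They introduce the tensors $B(t)$, up to normalisation, and prove that $B(t_\pm)$ lie on the boundary of the $(k-1)$'th G{\aa}rding cone, which gives \eqref{ends} in their setting. We make no assumption on the singular set. Second derivative estimates for \eqref{reg} with fixed $\ep>0$ are due to Gursky \& Viaclovsky \cite{GV03} and Guan \cite{Guan08}, and the $BV$ bound in Theorem \ref{TA}(ii) parallels a known property of $k$-convex functions \cite{CT05}. For related dissipation measures in fluid mechanics, see De Rosa \& Inversi \cite{DI24}.

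\begin{rmk}
We do not determine $\mathcal R$ when $k\geq3$. Our results concern the set $N$ and not the possibly larger set on which $u$ fails to be smooth; we do not prove that the latter has dimension at most $n-1$. We also do not address uniqueness, and we make no claim about viscosity solutions that do not arise as in Definition \ref{vv}.
\end{rmk}

The proof of Theorem \ref{TB} has three steps.
\begin{enumerate}
\item We prove a maximum principle for the gradient in regions where $u_j$ is close to an affine function. It shows that near a shock point $du_j$ is asymptotically confined to the segment $[\xi_-,\xi_+]$. The mechanism, a large negative eigenvalue at a maximum point, is the one behind the gradient estimate of Chou \& Wang \cite{CW01}.
\item We bound $\ep_j|\nabla^2u_j|$ in terms of the distance from $du_j$ to the boundary of any ball containing its range. The weight we use is modelled on Cheng's gradient estimate for harmonic maps \cite{Che80}. This bound is the source of \eqref{ends}.
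\item We pass to the limit in the graphs of $du_j$, as in Fu's theory of Monge-Amp\`ere functions \cite{Fu89}. Only minors of order at most $k$ are controlled, by integral estimates in the spirit of Trudinger \& Wang \cite{TW99}. We show that this suffices to identify the limit over almost all of $J$ with the ruled manifold swept out by the segments $[\xi_-,\xi_+]$.
\end{enumerate}

The paper is organised as follows. Section \ref{s2} contains Steps 1 and 2 and the proof of Theorem \ref{TA}. Section \ref{s3} contains Step 3 and the proofs of Theorems \ref{TB} and \ref{TC}. Theorem \ref{TD} is proved in Section \ref{s4}.

\section{Proof of Theorem \ref{TA}: estimates for the regularised equation}\label{s2}

In Sections \ref{s2} and \ref{s3} we work in a coordinate ball $\mathcal V\Subset\Omega$. We write $\partial u$ and $\partial^2u$ for coordinate derivatives and $\BB_r(z)$ for coordinate balls, and we use the Euclidean norm on $\R^n$. Positive constants $c,C$ may depend on $(f,\Gamma)$, on $g_0$ and on $\sup_j\|u_j\|_{C^1(\mathcal V)}$, but not on $j$. In Lemmas \ref{ineq}--\ref{hess} we drop the index $j$.

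\subsection{Differential inequalities}

Put $B=B_u$ and $m=\ep\tr B$. Then \eqref{reg} reads $f(B+mg_0)=\frac12(1+n\ep)e^{2u}$, where $f$ acts on eigenvalues with respect to $g_0$. Let $F^{il}$ be the derivative of $f$ at $B+mg_0$ and let $\mathcal F$ be its trace, so that $\mathcal F\geq f(e)=1$ by concavity and homogeneity. Define
\[
a^{il}=\frac{F^{il}+\ep\mathcal Fg_0^{il}}{(1+n\ep)\mathcal F},\qquad L\phi=a^{il}\nabla_{il}\phi+\langle du,d\phi\rangle-2a^{il}\nabla_iu\nabla_l\phi,
\]
\[
Q=a^{il}g_0^{pq}\nabla_{ip}u\nabla_{lq}u,\qquad|d\phi|_a^2=a^{il}\nabla_i\phi\nabla_l\phi,
\]
and let $\lambda_{\min}$ be the smallest eigenvalue of $B$.

\begin{lem}\label{ineq}
For a suitable constant $C_0$, the function $s=\Delta u+C_0$ is comparable to $1+|\nabla^2u|$, and $0<m\leq C\ep s$. If $\ell$ is affine, $v=u-\ell$ and $\Phi$ is a positive definite quadratic form on $\R^n$, then
\begin{gather}
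|Lv|\leq C,\qquad Ls\geq-Cs^2,\label{i1}\\
L\Phi(\partial v)\geq cQ-C,\qquad|d\Phi(\partial v)|_a^2\leq C(1+Q),\label{i2}\\
Q\geq c\ep s^2-C,\qquad Q\geq c\lambda_{\min}^2-C.\label{i3}
\end{gather}
Here the constants also depend on $\Phi$ and on an upper bound for $|\partial\ell|$.
\end{lem}

\begin{proof}
Every $\lambda\in\Gamma$ satisfies $\lambda_2+\dots+\lambda_n\geq0$. Otherwise, averaging over permutations would give $(\lambda_1,-b,\dots,-b)\in\Gamma$ with $b>0$ and $\lambda_1>0$, and hence $(\lambda_1,0,\dots,0)\in\Gamma$, contrary to \eqref{a4}. By symmetry $\lambda_i\leq\sigma_1(\lambda)$ for all $i$, so $|\lambda|\leq C\sigma_1(\lambda)$. Applying this to $B+mg_0$ gives $\tr B>0$ and $|B|\leq C\tr B$. Since $B=\nabla^2u+O(1)$, the first assertion follows.

The tensor $a$ has trace one, commutes with $B$ and satisfies $a\geq c\ep g_0^{-1}$. As $f$ is concave and symmetric, the largest eigenvalue of $a$, which is at least $\frac1n$, corresponds to $\lambda_{\min}$. This gives \eqref{i3}.

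Let $\Psi=\frac12e^{2u}$. By homogeneity, by differentiating the equation, and by concavity, respectively,
\[
a^{il}B_{il}=\mathcal F^{-1}\Psi,\qquad a^{il}\nabla_pB_{il}=\mathcal F^{-1}\nabla_p\Psi,\qquad a^{il}\Delta B_{il}\geq\mathcal F^{-1}\Delta\Psi .
\]
The first identity gives $|Lv|\leq C$. Using \eqref{B} and commuting derivatives, we have $a^{il}\Delta B_{il}=L\Delta u+O(s^2)$, so the inequality gives $Ls\geq-Cs^2$. In the same way, the second identity gives $L(Xu)=2a^{il}\nabla_iX^p\nabla_{lp}u+O(1)$ for each coordinate vector field $X$. Hence $|L(\partial_pu)|\leq C(1+\sqrt Q)$. Finally $cQ-C\leq\sum_p|d(\partial_pu)|_a^2\leq C(1+Q)$, and \eqref{i2} follows from the chain rule and the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Gradient and second derivative estimates}

\begin{lem}[Maximum principle for the gradient]\label{grad}
Given a positive definite quadratic form $\Phi$, $\xi\in\R^n$ and $\eta\in(0,1)$, there exists $\delta>0$, independent of $j$, with the following property. Let $r\leq1$, let $D\subset\BB_r(z)\Subset\mathcal V$ be an open set containing $z$, and let $v=u-\ell$, where $\ell$ is affine with gradient $\xi$. If $|v|\leq\delta r$ in $D$, then
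\[
\Phi(\partial v(z))\leq\Lambda+3\eta,\qquad\text{where }\Lambda=\sup_{\partial D\cap\BB_r(z)}\Phi(\partial v)\text{ and }\sup\nolimits_\emptyset=0 .
\]
\end{lem}

\begin{proof}
Suppose the inequality fails. Let $A=1+\sup_{\mathcal V}\Phi(\partial v)\leq C$ and
\[
G=\Phi(\partial v)+\frac{\eta}{\delta r}v-\frac A{r^2}|x-z|^2 .
\]
Then $G(z)>\Lambda+2\eta$, while $G\leq\Lambda+\eta$ on $\partial D$. So $G$ attains its maximum over $\overline D$ at a point of $D$, and $\Phi(\partial v)>\eta$ there. Write $\Phi(p)=p\cdot Ep$ with $E$ symmetric, and put $w=E\partial v$ at this point. The equation $w\cdot\partial G=0$ gives
\[
2\,\partial^2u(w,w)\leq-\frac{\eta^2}{\delta r}+\frac Cr .
\]
For small $\delta$ it follows that $\lambda_{\min}\leq-c\eta^2/(\delta r)$. By Lemma \ref{ineq},
\[
0\geq LG\geq\frac{c\eta^4}{\delta^2r^2}-\frac C{\delta r^2},
\]
which is impossible if $\delta$ is small enough.
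\end{proof}

\begin{lem}[Second derivative estimate]\label{hess}
Suppose $\sqrt\ep\leq r\leq1$ and $|\partial u-\xi|\leq\varrho$ in $\BB_r(z)\Subset\mathcal V$. Then
\[
\ep s\leq C\Big(\varrho^2-|\partial u-\xi|^2+\frac{\sqrt\ep}r\Big)\quad\text{in }\BB_{r/2}(z),
\]
where $C$ also depends on an upper bound for $|\xi|+\varrho$.
\end{lem}

\begin{proof}
Let $\psi$ be the expression in brackets, so that $\sqrt\ep/r\leq\psi\leq C$. Let $\chi=1-|x-z|^2/r^2$ and $H=\chi^2s/\psi$. At a maximum point of $H$ in $\BB_r(z)$ we have $d\log s=d\log\psi-2\,d\log\chi$. Hence, by \eqref{i1} and \eqref{i2},
\begin{align*}
0\geq L\log H&=\frac{Ls}s-\frac{L\psi}\psi-|d\log s|_a^2+|d\log\psi|_a^2+2L\log\chi\\
&\geq-Cs+\frac{cQ-C}\psi-\frac{C\sqrt{1+Q}}{\psi r\chi}-\frac C{r^2\chi^2}.
\end{align*}
We multiply by $\psi$, absorb the term containing $\sqrt{1+Q}$ and use \eqref{i3}. This gives $\ep s^2\leq C\psi s+C(r\chi)^{-2}$, and so
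\[
\ep s\leq C\psi+\frac{C\sqrt\ep}{r\chi}\leq\frac{C\psi}\chi .
\]
Thus $\ep H\leq C$ at the maximum point, and therefore throughout $\BB_r(z)$.
\end{proof}

\subsection{Proof of Theorem \ref{TA}}

We restore the index $j$. For $x\in\mathcal V$, let $K(x)$ be the set of all limits of $\partial u_{j_i}(x_i)$ with $j_i\to\infty$ and $x_i\to x$. The graph of $K$ is closed in $\mathcal V\times\R^n$. For $\xi\in K(x)$, let $\overline m(x,\xi)$ be the largest limit of $\ep_{j_i}s_{j_i}(x_i)$ along sequences with $(x_i,\partial u_{j_i}(x_i))\to(x,\xi)$, and set $\overline m=0$ off the graph of $K$. Lemma \ref{hess} with $\xi=0$ shows that $\overline m$ is locally bounded, and it is upper semicontinuous by construction.

\begin{prop}\label{cluster}
\begin{enumerate}[(a)]
\item If $x\notin N$, then $K(x)=\{\partial u(x)\}$ and $\overline m(x,\cdot)=0$.
\item If $x\in J$, then $K(x)\subset[\xi_-,\xi_+]$, and for $\xi\in K(x)$,
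\begin{equation}\label{parab}
\overline m(x,\xi)\leq C|\xi-\xi_-||\xi-\xi_+| .
\end{equation}
If moreover $w\in\R^n$ satisfies $(\xi_+-\xi_-)\cdot w>0$, then $K(x\pm rw)$ shrinks to $\{\xi_\pm\}$ as $r\downarrow0$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $x=0$.

(a) Let $\ell$ be the tangent affine function of $u$ at $0$. Given $\eta$, take $\delta$ from Lemma \ref{grad} with $\Phi=|\cdot|^2$. For small $r$ we have $|u-\ell|<\delta r$ on $\overline{\BB_{2r}(0)}$, and the same holds for $u_j$ when $j$ is large. Lemma \ref{grad} with $D=\BB_r(z)$ gives $|\partial u_j-\partial u(0)|^2\leq3\eta$ in $\BB_r(0)$. Lemma \ref{hess} then gives $\overline m(0,\cdot)\leq C\eta$. Now let $\eta\to0$.

(b) Put $\bar\xi=\frac12(\xi_++\xi_-)$ and $\zeta=\frac12(\xi_+-\xi_-)$, so that
\[
u(y)=u(0)+\bar\xi\cdot y+|\zeta\cdot y|+o(|y|).
\]
Fix $\theta,\eta\in(0,1)$. We apply the argument of (a) on balls of radius comparable to $\theta r$ that do not meet $\{\zeta\cdot y=0\}$. It shows that for all small $r$, and all $j$ large depending on $r$,
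\begin{equation}\label{sides}
|\partial u_j-\xi_\pm|\leq\eta\quad\text{in }\BB_{2r}(0)\cap\{\pm\zeta\cdot y>\theta r\}.
\end{equation}
This proves the last assertion.

Next fix $\Phi$ and $\eta$, take $\delta<1$ from Lemma \ref{grad} with $\xi=\bar\xi$, and put $\theta=\delta/3$. Let $v=u_j-u(0)-\bar\xi\cdot y$ and, for $z$ near $0$, let $D=\BB_r(z)\cap\{|\zeta\cdot y|<2\theta r\}$. For $r$ small and $j$ large we have $|v|\leq\delta r$ in $D$. By \eqref{sides}, $\partial v$ is within $\eta$ of $\pm\zeta$ on $\partial D\cap\BB_r(z)$. Applying Lemma \ref{grad} and letting $\eta\to0$, we find
\[
\Phi(\xi-\bar\xi)\leq\Phi(\zeta)\quad\text{for all }\xi\in K(0).
\]
Take $\Phi(p)=(\zeta\cdot p)^2+A|p^\perp|^2$, where $p^\perp$ is the component of $p$ orthogonal to $\zeta$, and let $A\to\infty$. This gives $K(0)\subset[\xi_-,\xi_+]$.

Consequently, for each $\varrho>|\zeta|$ we have $|\partial u_j-\bar\xi|\leq\varrho$ on a fixed ball about $0$ for large $j$. By Lemma \ref{hess}, $\overline m(0,\xi)\leq C(|\zeta|^2-|\xi-\bar\xi|^2)$, which is \eqref{parab}.
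\end{proof}

\begin{proof}[Proof of Theorem \ref{TA}]
Part (i) is Lemma \ref{hess} with $\xi=0$. Part (iii) is Proposition \ref{cluster}(a); the continuity of $du$ when $N=\emptyset$ follows because the graph of $K$ is closed.

For (ii), integration by parts shows that $s_j$ is bounded in $L^1_{\mathrm{loc}}$. By Lemma \ref{ineq} so is $\partial^2u_j$, and hence $\partial u\in BV_{\mathrm{loc}}$. We use the Federer-Vol'pert theorem \cite[Theorem 3.78]{AFP00}: the approximate discontinuity set of a $BV$ function is countably $\HH^{n-1}$-rectifiable, and $\HH^{n-1}$-almost every point of it is an approximate jump point at which the jump direction is normal to the set.

The rescalings $r^{-1}(u(x+ry)-u(x))$ are uniformly Lipschitz. At a point of approximate continuity of $\partial u$ they therefore converge to a linear function, so $u$ is differentiable there. At an approximate jump point they converge to the maximum or the minimum of two distinct linear functions. The minimum is excluded because $\Delta u\geq-C$. So such a point belongs to $J$, with $[du]$ conormal to the jump, and (ii) follows.
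\end{proof}

\section{Proof of Theorems \ref{TB} and \ref{TC}: the curvature of a shock}\label{s3}

In this section $\Gamma=\Gamma_k^+$ with $2\leq k\leq n$. The regularised equation is
\begin{equation}\label{regk}
\sigma_k(B_{u_j}+m_jg_0)=c_{n,k}(1+n\ep_j)^ke^{2ku_j},\qquad m_j=\ep_j\tr B_{u_j}.
\end{equation}
By Theorem \ref{TA}(i), after shrinking $\mathcal V$ we may assume $0<m_j\leq C_1$.

\subsection{Integral bounds for minors}

Let $P_i$ be the sum of the absolute values of all minors of $\partial^2u_j$ of order at most $i$, the minor of order zero being $1$. We use two facts about $\mu\in\overline{\Gamma_k^+}$ with $\mu_1\geq\dots\geq\mu_n$, where $(\mu|a)$ denotes $\mu$ with $\mu_a$ deleted:
\begin{align}
|\mu_{a_1}\cdots\mu_{a_i}|&\leq C\sigma_i(\mu)&&\text{for distinct }a_1,\dots,a_i\text{ and }i\leq k-1,\label{F1}\\
\sigma_{k-1}(\mu|a)&\geq c\,\sigma_{k-1}(\mu)&&\text{for }a\geq k.\label{F2}
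\end{align}
The second is due to Lin \& Trudinger \cite{LT94}. For the first, note that $(\mu|a)\in\overline{\Gamma_{k-1}^+}$ and $\sum_a\sigma_i(\mu|a)=(n-i)\sigma_i(\mu)$. Hence
\[
|\mu_a|\sigma_{i-1}(\mu|a)=|\sigma_i(\mu)-\sigma_i(\mu|a)|\leq n\sigma_i(\mu),
\]
and \eqref{F1} follows by induction.

\begin{lem}\label{minors}
$P_k$ is bounded in $L^1_{\mathrm{loc}}(\mathcal V)$, uniformly in $j$.
\end{lem}

\begin{proof}
At each point choose $b\geq0$ such that $S=B_{u_j}+(m_j-b)g_0$ has eigenvalues $\mu\in\partial\Gamma_k^+$. Concavity and homogeneity give $b\leq f(B_{u_j}+m_jg_0)\leq C$, so $S=\partial^2u_j+O(1)$. Therefore $\sigma_i(S)$ is a linear combination of minors of $\partial^2u_j$ of order $i$, with smooth coefficients, plus $O(P_{i-1})$. Each such minor is the divergence of a vector field of size $O(P_{i-1})$, because $\partial u_j$ is bounded. Hence for any cutoff function $\chi\geq0$ and any $i\geq1$,
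\begin{equation}\label{parts}
\Big|\int\chi^2\sigma_i(S)\,dx\Big|\leq C_\chi\int\chi P_{i-1}\,dx .
\end{equation}
For $i\leq k-1$, \eqref{F1} gives $P_i\leq C(\sigma_i(S)+P_{i-1})$. By \eqref{parts} and induction, $P_{k-1}$ is bounded in $L^1_{\mathrm{loc}}$.

Let $\kappa=\max_{a\geq k}|\mu_a|$. Any $k$ distinct indices include one that is at least $k$, so $P_k\leq C(P_{k-1}+\sigma_{k-1}(S)\kappa)$ by \eqref{F1}. Since $\sigma_k(\mu)=0$, \eqref{F2} gives
\[
-(k+1)\sigma_{k+1}(\mu)=\sum_a\sigma_{k-1}(\mu|a)\mu_a^2\geq c\,\sigma_{k-1}(\mu)\kappa^2,
\]
with the convention $\sigma_{n+1}=0$. Now \eqref{parts} with $i=k+1$ yields
\[
\int\chi^2\sigma_{k-1}(S)\kappa^2\,dx\leq C_\chi\int\chi\big(P_{k-1}+\sigma_{k-1}(S)\kappa\big)\,dx .
\]
By the Cauchy-Schwarz inequality, $\sigma_{k-1}(S)\kappa^2$ is bounded in $L^1_{\mathrm{loc}}$, and hence so is $P_k$.
\end{proof}

\subsection{The limit of the gradient graphs}

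Let $(x,\xi)$ be the coordinates on $T^*\mathcal V=\mathcal V\times\R^n$ and let $\gamma_j(x)=(x,\partial u_j(x))$. We say that a differential form on $T^*\mathcal V$ has \textit{order at most $i$} if each of its terms contains at most $i$ of the factors $d\xi_1,\dots,d\xi_n$.

By Lemma \ref{minors}, we may pass to a subsequence with the following property. For each $n$-form $\omega$ of order at most $k$ with continuous coefficients, there is a signed Radon measure $\langle\omega\rangle$ on $T^*\mathcal V$ such that
\[
\int\phi\,d\langle\omega\rangle=\lim_{j\to\infty}\int_{\mathcal V}\gamma_j^*(\phi\,\omega)\quad\text{for all }\phi\in C_c^0(T^*\mathcal V).
\]
These measures are supported in the graph of $K$, they are additive in $\omega$, and $\langle\phi\omega\rangle=\phi\langle\omega\rangle$ for continuous $\phi$.

The next lemma is a version of the classical locality property of normal currents (compare \cite[4.1.15]{Fed69}).

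\begin{lem}\label{local}
Let $h\in C^1(T^*\mathcal V)$, and let $\alpha$ be an $(n-1)$-form of order at most $k-1$ with continuous coefficients. Then the restriction of $\langle dh\wedge\alpha\rangle$ to $\{h=0\}$ is zero.
\end{lem}

\begin{proof}
We may assume that $\alpha$ has constant coefficients. Take $\theta\in C_c^\infty(\R)$ with $\theta'(0)=1$, and $\phi\in C_c^\infty(T^*\mathcal V)$. We apply Stokes' theorem to $\gamma_j^*(\delta\,\theta(h/\delta)\phi\,\alpha)$ and let $j\to\infty$. This gives
\[
\int\phi\,\theta'(h/\delta)\,d\langle dh\wedge\alpha\rangle=-\delta\int\theta(h/\delta)\,d\langle d\phi\wedge\alpha\rangle .
\]
The conclusion follows by dominated convergence as $\delta\to0$.
\end{proof}

To apply Lemma \ref{local}, we need the segments $[\xi_-,\xi_+]$ to lie in $C^1$ submanifolds of $T^*\mathcal V$. We write $x=(x',y)$ and $\xi=(\xi',p)$, with $x',\xi'\in\R^{n-1}$.

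\begin{lem}\label{lusin}
Up to an $\HH^{n-1}$-null set, $J\cap\mathcal V$ is a countable union of Borel sets $F$ with the following property. After permuting the coordinates, there are $C^1$ functions $q,\mathbf a,\mathbf b$ of $x'$ such that for all $x\in F$,
\[
y=q(x'),\qquad\mathbf b(x')=-\partial q(x'),\qquad\xi'_\pm=\mathbf a(x')+p_\pm\mathbf b(x'),\qquad p_-<p_+ .
\]
\end{lem}

\begin{proof}
It suffices to treat the set $J_*$ of shock points at which $p_+\neq p_-$, and we label $\xi_\pm$ so that $p_+>p_-$. Up to a null set, $J_*$ is covered by countably many $C^1$ graphs $y=q(x')$, each having conormal $[du]$ at the points it is used to cover. In particular, a subset of $J_*$ whose projection to the $x'$-plane is Lebesgue null is itself $\HH^{n-1}$-null. For $x\in J_*$, define $\mathbf a(x)$ and $\mathbf b(x)$ by $\xi'_\pm=\mathbf a(x)+p_\pm\mathbf b(x)$.

By Proposition \ref{cluster}(b), for each $x\in J_*$ there are rational numbers $y_1<y<y_2$ and $p_1<p_2$ such that $\{x'\}\times[y_1,y_2]\subset\mathcal V$ and
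\begin{equation}\label{line}
p<p_1\text{ on }K(x',\tilde y)\text{ if }y_1\leq\tilde y<y,\qquad p>p_2\text{ on }K(x',\tilde y)\text{ if }y<\tilde y\leq y_2 .
\end{equation}
Fix these four numbers and let $J'$ be the set of $x\in J_*$ for which they work. Let $U$ be the open set of all $x'$ for which $\{x'\}\times[y_1,y_2]\subset\mathcal V$ and the conditions in \eqref{line} hold at $\tilde y=y_1$ and $\tilde y=y_2$. For $\eta\in C_c^\infty((p_1,p_2))$ and $i<n$, define on $U$
\[
Z_j^i(x')=\int_{y_1}^{y_2}\eta(\partial_yu_j)\,\partial_iu_j\,\partial_y^2u_j\,dy .
\]
Over a compact subset of $U$ and for large $j$, the integrand vanishes near $y_1$ and $y_2$. For $l<n$ we have $\partial_l(\eta(\partial_yu_j)\partial_y^2u_j)=\partial_y(\eta(\partial_yu_j)\partial_l\partial_yu_j)$, so an integration by parts gives
\[
\partial_lZ_j^i=\int_{y_1}^{y_2}\eta(\partial_yu_j)\big(\partial_i\partial_lu_j\,\partial_y^2u_j-\partial_i\partial_yu_j\,\partial_l\partial_yu_j\big)\,dy .
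\]
Since $k\geq2$, Lemma \ref{minors} shows that $Z_j=(Z_j^i)_{i<n}$ is bounded in $W^{1,1}_{\mathrm{loc}}(U)$. A subsequence converges almost everywhere to some $Z\in BV_{\mathrm{loc}}(U)$. By Fatou's lemma, $\liminf_j\int_{y_1}^{y_2}|\partial_y^2u_j|\,dy<\infty$ along this subsequence for almost every $x'$.

Let $x\in J'$ lie over a point $x'$ at which both of these properties hold. By \eqref{line}, the points of $\{x'\}\times[y_1,y_2]$ where $\eta(\partial_yu_j)\neq0$ converge to $x$. Since $K(x)\subset[\xi_-,\xi_+]$, at these points we have $\partial_iu_j=\mathbf a_i(x)+\mathbf b_i(x)\partial_yu_j+o(1)$, uniformly. Substituting $p=\partial_yu_j$ in the integral, we obtain
\[
Z(x')=\mathbf a(x)\int\eta(p)\,dp+\mathbf b(x)\int p\,\eta(p)\,dp .
\]
Two choices of $\eta$ show that $\mathbf a$ and $\mathbf b$ agree, almost everywhere on $J'$, with $BV$ functions of $x'$. Such functions are approximately differentiable almost everywhere \cite[Theorem 3.83]{AFP00}. They therefore agree with $C^1$ functions outside sets of arbitrarily small measure \cite[3.1.16]{Fed69}, and the lemma follows.
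\end{proof}

Let $F$ be as in Lemma \ref{lusin}. Discarding a null set, we may assume that $F$ consists of approximate jump points of $\partial u$. Define
\[
\Sigma=\{y=q(x'),\ \xi'=\mathbf a(x')+p\,\mathbf b(x')\},\qquad\Sigma_F=\{(x,\xi):x\in F,\ \xi\in[\xi_-,\xi_+]\}\subset\Sigma .
\]
Then $\Sigma$ is an $n$-dimensional $C^1$ manifold with coordinates $(x',p)$. We orient $\Sigma$ by $dx'\wedge dp$ and $\mathcal V$ by $dx'\wedge dy$.

\begin{prop}\label{ruled}
Let $\omega$ be an $n$-form of order at most $k$ with continuous coefficients. Then the restriction of $\langle\omega\rangle$ to $F\times\R^n$ is the measure given by integrating $\omega$ over $\Sigma_F$.
\end{prop}

\begin{proof}
By Proposition \ref{cluster}(b), the restriction is carried by $\Sigma_F$. By Lemma \ref{local} with $h=\xi_i-\mathbf a_i-p\,\mathbf b_i$ and $i<n$, it does not change if a factor $d\xi_i$ in a term of $\omega$ is replaced by $d(\mathbf a_i+p\,\mathbf b_i)$. This replacement does not raise the order. After finitely many such steps only $dx'$, $dy$ and $dp$ occur, so the order is at most $1\leq k-1$. We may then apply Lemma \ref{local} with $h=y-q$ to replace $dy$ by $dq$. None of these replacements changes the pull-back of $\omega$ to $\Sigma$. It therefore suffices to treat $\omega=dx'\wedge dp$.

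For $\eta\in C^1(\R)$ we have $\gamma_j^*(\eta'(p)\,dx'\wedge dp)=\partial_y(\eta(\partial_yu_j))\,dx$. Hence the projection of $\eta'(p)\langle dx'\wedge dp\rangle$ to $\mathcal V$ is the $y$-derivative of the $BV$ function $\eta(\partial_yu)$. On $F$ this derivative is given by the jump, and equals $(\eta(p_+)-\eta(p_-))\,dx'$. As $\eta'$ is arbitrary and $(x',p)$ are coordinates on $\Sigma$, the restriction of $\langle dx'\wedge dp\rangle$ to $F\times\R^n$ is Lebesgue measure on $\{x\in F,\ p_-\leq p\leq p_+\}$.
\end{proof}

\subsection{Proof of Theorem \ref{TB}}

We first express the curvature as a differential form. Let $e_1,\dots,e_n$ be an oriented $g_0$-orthonormal frame with dual coframe $\theta^i$, and let $D\xi$ be the covariant differential of the tautological covector on $T^*\mathcal V$. Define
\[
\beta_i=(D\xi)(e_i)+\sum_l\big(-\xi\otimes\xi+\tfrac12|\xi|_{g_0}^2g_0-A_{g_0}\big)(e_i,e_l)\,\theta^l
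\]
and
\[
(\theta^1+z\beta_1)\wedge\dots\wedge(\theta^n+z\beta_n)=\sum_{i=0}^nz^i\omega_i .
\]
The form $\omega_i$ does not depend on the frame and has order at most $i$. By \eqref{B}, $\gamma_j^*\omega_i=\sigma_i(B_{u_j})\,dV_{g_0}$. Also
\[
\sigma_k[g_j]\,dV_{g_j}=e^{(n-2k)u_j}\sigma_k(B_{u_j})\,dV_{g_0}.
\]
By Lemma \ref{minors} these measures are locally bounded. Any subsequential limit is $e^{(n-2k)u}$ times the projection of $\langle\omega_k\rangle$ to $\mathcal V$, where $\langle\cdot\rangle$ is defined along a further subsequence. We set
\[
\mathcal D=\langle\omega_k\rangle-c_{n,k}e^{2ku}\langle\omega_0\rangle
\]
and note that $\langle\omega_0\rangle$ projects to $dV_{g_0}$.\medskip

\noindent\textbf{Step 1: $\mathcal D$ is carried by $N\times\R^n$.} Expanding \eqref{regk} in powers of $m_j$ gives
\begin{equation}\label{err}
\big|\sigma_k(B_{u_j})-c_{n,k}e^{2ku_j}\big|\leq C\ep_j+C\ep_js_jP_{k-1}.
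\end{equation}
The eigenvalues of $B_{u_j}+C_1g_0$ lie in $\Gamma_k^+$. So by \eqref{F1},
\[
P_{k-1}\,dV_{g_0}\leq C\sum_{i=0}^{k-1}\sigma_i(B_{u_j}+C_1g_0)\,dV_{g_0}=\gamma_j^*\widehat\omega,
\]
where $\widehat\omega$ is a fixed linear combination of $\omega_0,\dots,\omega_{k-1}$. If $\phi>\overline m$ is continuous, then $\ep_js_j\leq\phi\circ\gamma_j$ on any given compact set for large $j$. Since $\overline m$ is upper semicontinuous, it is locally a decreasing limit of such functions. Hence
\begin{equation}\label{Dbound}
|\mathcal D|\leq C\,\overline m\,\langle\widehat\omega\rangle .
\end{equation}
The claim now follows from Proposition \ref{cluster}(a).\medskip

\noindent\textbf{Step 2: the density on $J$.} Let $F$ and $\Sigma$ be as in Proposition \ref{ruled}. Let $\nu$ be the $g_0$-unit covector in the direction of $(\mathbf b,1)$, and write the fibre of $\Sigma$ over $x'$ as $\{\xi^\top+t\nu:t\in\R\}$ with $\xi^\top\perp\nu$. Then $\xi^\top$ and $\nu$ are $C^1$ in $x'$, and on $F$ they are the quantities appearing in \eqref{Bt}.

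At $x\in F$, choose the frame with $e_n$ dual to $\nu$. The tangent space of $\Sigma$ at $(x,\xi^\top+t\nu)$ has the oriented basis $\tilde e_1,\dots,\tilde e_{n-1},\partial_t$, where $\tilde e_l$ is the lift of $e_l$ along which $t$ is constant. For $i,l<n$,
\[
(\theta^i+z\beta_i)(\tilde e_l)=\delta_{il}+zB(t)(e_l,e_i),\qquad(\theta^i+z\beta_i)(\partial_t)=0,\qquad(\theta^n+z\beta_n)(\partial_t)=z .
\]
So $\sum_iz^i\omega_i$ takes the value $z\det(I+zg_0^{-1}B(t))$ on this basis. By Proposition \ref{ruled}, over $F$ we have $\langle\omega_0\rangle=0$ and
\begin{equation}\label{dens}
\langle\omega_i\rangle=\sigma_{i-1}(B(t))\,dt\,d\HH^{n-1}\quad\text{on }\{t_-\leq t\leq t_+\},\qquad1\leq i\leq k .
\end{equation}
Countably many such sets $F$ cover $N$ up to an $\HH^{n-1}$-null set. Together with Step 1, this proves \eqref{main}.\medskip

\noindent\textbf{Step 3: proof of \eqref{ends} and \eqref{sharp}.} By \eqref{dens}, the densities of $\mathcal D$ and $\langle\widehat\omega\rangle$ over $F$ are polynomials in $t$. Inserting \eqref{parab} into \eqref{Dbound}, we find for almost every $x\in F$ that
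\[
|\sigma_{k-1}(B(t))|\leq C(x)(t-t_-)(t_+-t)\quad\text{for }t_-\leq t\leq t_+ .
\]
This gives \eqref{ends}.

Finally, by \eqref{Bt} the polynomial $\sigma_{k-1}(B(t))$ has leading term $2^{1-k}\binom{n-1}{k-1}t^{2k-2}$, so it is not identically zero. If $\HH^{n-1}(N\cap U)>0$, then $\mathcal D$ is therefore non-zero over $U$, whichever subsequence was used to define it. If either quantity in \eqref{sharp} tended to zero along a subsequence, then $\mathcal D$ would vanish over $U$ for that subsequence. For the first quantity this is immediate, and for the second it follows from \eqref{err} and Lemma \ref{minors}. This proves \eqref{sharp}.\qed

\subsection{Proof of Theorem \ref{TC}}

When $k=2$, the form $\widehat\omega$ is a combination of $\omega_0$ and $\omega_1$. The projection of $\langle\widehat\omega\rangle$ is therefore a multiple of $\Delta u$ plus a bounded function. The derivative of a $BV$ function vanishes on $\HH^{n-1}$-null sets \cite[Lemma 3.76]{AFP00}, so \eqref{Dbound} gives $\mathcal R=0$.

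The polynomial $\sigma_1(B(t))$ is quadratic with leading coefficient $\frac{n-1}2$, and by \eqref{ends} it vanishes at $t_\pm$. Hence
\[
\int_{t_-}^{t_+}\sigma_1(B(t))\,dt=\frac{n-1}2\int_{t_-}^{t_+}(t-t_-)(t-t_+)\,dt=-\frac{n-1}{12}(t_+-t_-)^3 .
\]
Since $e^{(n-4)u}(t_+-t_-)^3\,\HH^{n-1}=|[du]|_g^3\,\HH_g^{n-1}$, every subsequential limit is the right-hand side of \eqref{k2}. So the whole sequence converges to it.

Finally, $\sigma_1[g_j]=-R_{g_j}/(2(n-1))$, and expanding \eqref{regk} gives
\[
\sigma_2[g_j]=c_{n,2}(1+n\ep_j)^2-\frac{1+n\ep_j/2}{4(n-1)}\,\ep_jR_{g_j}^2 .
\]
Thus \eqref{diss} follows from \eqref{k2}.\qed

\section{Proof of Theorem \ref{TD}: the Chern-Gauss-Bonnet formula}\label{s4}

In this section $n=4$ and $k=2$. We compare $g$ with a smooth metric $h$ that solves the equation to high order at the boundary.

\subsection{The divergence structure}

For a metric $h$ and a symmetric tensor $S$, put $T(S)=(\tr_hS)h-S$. The first identity below is well known; see e.g.~\cite{GG21}.

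\begin{lem}\label{div}
Let $h$ be a smooth metric on a four-manifold, let $v$ be smooth and let $\hat h=e^{2v}h$. With all operations taken with respect to $h$,
\begin{gather}
\sigma_2[\hat h]\,dV_{\hat h}=\big(\sigma_2[h]+\operatorname{div}X_h[v]\big)\,dV_h,\label{divid}\\
X_h[v]:=T(-A_h)\nabla v+\tfrac12T(\nabla^2v)\nabla v+\tfrac12|dv|^2\nabla v .\nonumber
\end{gather}
Moreover, for $\phi\in C_c^\infty$,
\begin{equation}\label{weak}
\int\phi\operatorname{div}X_h[v]\,dV_h=\int\Big(\big\langle vT(-A_h)-\tfrac12T(dv\otimes dv),\nabla^2\phi\big\rangle-\tfrac12|dv|^2\langle dv,d\phi\rangle\Big)dV_h .
\end{equation}
\end{lem}

\begin{proof}
Let $E=-dv\otimes dv+\frac12|dv|^2h$. We expand $\sigma_2(-A_h+\nabla^2v+E)$ using $\sigma_2(S+S')=\sigma_2(S)+\langle T(S),S'\rangle+\sigma_2(S')$. We have $\operatorname{div}T(A_h)=0$ by the Bianchi identity. In dimension four we also have $\sigma_2(E)=0$ and
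\begin{gather*}
\langle T(E),\nabla^2v\rangle=\tfrac12\operatorname{div}(|dv|^2\nabla v),\qquad\langle T(E),-A_h\rangle=-\tfrac12\operatorname{Ric}(\nabla v,\nabla v),\\
\sigma_2(\nabla^2v)=\tfrac12\operatorname{div}\big(T(\nabla^2v)\nabla v\big)+\tfrac12\operatorname{Ric}(\nabla v,\nabla v).
\end{gather*}
Adding these gives \eqref{divid}. Since $T(\nabla^2v)\nabla v=-\operatorname{div}T(dv\otimes dv)$, integration by parts gives \eqref{weak}.
\end{proof}

\subsection{Estimates near the boundary}\label{s42}

Let $h=e^{2u_*}g_0$ be smooth in $M\backslash\partial M$, with
\[
u_*=-\log d+c_1d+c_2d^2+c_3d^3\quad\text{near }\partial M,\qquad c_i\in C^\infty(\partial M).
\]
Then $-h^{-1}A_h$ is smooth up to the boundary, where it equals $\frac12I$. For a function $\phi$, put $\hat h=e^{2\phi}h$ and $\mathcal N[\phi]=f(\lambda(-h^{-1}A_{\hat h}))-\frac12e^{2\phi}$. Write $\|\phi\|=|\phi|+|d\phi|_h+|\nabla_h^2\phi|_h$ for the pointwise norm. Since $f_{\lambda_i}(e)=\frac14$, when $d$ and $\|\phi\|$ are small we have
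\begin{equation}\label{lin}
\mathcal N[\phi]=\mathcal N[0]+\tfrac14\Delta_h\phi-\phi+O\big(d\|\phi\|+\|\phi\|^2\big).
\end{equation}
Also, for $c\in C^\infty(\partial M)$,
\[
\big(\tfrac14\Delta_h-1\big)(c\,d^\gamma)=\tfrac14(\gamma-4)(\gamma+1)\,c\,d^\gamma+O(d^{\gamma+1}).
\]
The coefficient is non-zero for $\gamma=1,2,3$. So there is a unique choice of $c_1,c_2,c_3$, each locally determined by $g_0$, for which $\mathcal N[0]=O(d^4)$. We fix this choice. Then $\sigma_2[h]=\frac32+O(d^4)$.\medskip

The following construction of $\mathcal B$ is that of Graham \& Gursky \cite{GG21}, who also compute it explicitly. The flux of $X_{g_0}[u_*]$ out of $\{d>r\}$ has an expansion
\[
\int_{\partial M}\big(b_0r^{-3}+b_1r^{-2}+b_2r^{-1}+b_3\big)+O(r),
\]
where the $b_i$ are locally determined. The Chern-Gauss-Bonnet formula for $(M,g_0)$ reads
\[
8\pi^2\chi(M)=\int_M\big(\tfrac14|W_{g_0}|^2+4\sigma_2[g_0]\big)\,dV_{g_0}+\int_{\partial M}\mathcal B_0,
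\]
with a local integrand $\mathcal B_0$. We set $\mathcal B=\mathcal B_0-4b_3$. By \eqref{divid}, $\int_{\{d>r\}}\sigma_2[h]\,dV_h$ is a polynomial in $r^{-1}$ of degree at most three plus $o(1)$. Its constant term $I$ satisfies
\begin{equation}\label{CGBh}
8\pi^2\chi(M)=\frac14\int_M|W_{g_0}|^2\,dV_{g_0}+4I+\int_{\partial M}\mathcal B .
\end{equation}

\begin{lem}\label{bdry}
Let $v=u-u_*$. Near $\partial M$ we have $|v|\leq Cd^{7/2}$ and $|dv|_h\leq C$. Moreover, for small $r$,
\[
\int_{\{r<d<2r\}}|dv|_h^2\,dV_h\leq Cr^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\phi=\eta(d/d_0)^{7/2}$. By \eqref{lin}, on $\{d\leq d_0\}$,
\[
\mathcal N[\pm\phi]=\mp\tfrac9{16}\phi+O\big((d_0+\eta+\eta^{-1}d_0^4)\phi\big).
\]
We first fix $\eta$ small and then $d_0$ small, so that $\mathcal N[\phi]<0<\mathcal N[-\phi]$ and both metrics $e^{\pm2\phi}h$ are admissible on $\{d\leq d_0\}$. By \eqref{bc}, we may also arrange that $|v|\leq\eta$ there.

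Now $v-\phi\leq0$ on $\{d=d_0\}$ and $v-\phi\to0$ at $\partial M$. If $v-\phi$ had a positive maximum $b$, then $\phi+b$ would touch $v$ from above at an interior point. Since $u$ is a viscosity solution, being a locally uniform limit of solutions to \eqref{reg}, we would get $\mathcal N[\phi+b]\geq0$ at that point. But $\mathcal N[\phi+b]<\mathcal N[\phi]<0$. Hence $v\leq\phi$, and in the same way $v\geq-\phi$.

Next we use the interior gradient estimate of Chu, Li \& Li \cite[Theorem 7.1]{CLL23}, in the form in which it is used in \cite{DN25}. If $e^{2w}h$ is a smooth solution to \eqref{reg} on a coordinate ball, then $|dw|_h$ is bounded at the centre. The bound depends on $(f,\Gamma)$, the radius, $\sup|w|$ and $C^3$ bounds for $h$ and $h^{-1}$, but not on $\ep$. Each point near $\partial M$ is the centre of such a ball of uniform size on which $h$ is uniformly controlled, and on this ball $|u_j-u_*|\leq1$ for large $j$. Therefore $|dv|_h\leq C$.

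Since $\sigma_1[g_j]>0$, it also follows that $\Delta_hv\geq-C$ near $\partial M$ in the sense of distributions. Let $\psi$ be a cutoff function equal to $1$ on $\{r\leq d\leq2r\}$ and supported in $\{r/2<d<4r\}$, with $|d\psi|_h\leq C$. Let $\Lambda\leq Cr^{7/2}$ be the supremum of $|v|$ on the support of $\psi$. Testing the inequality with $\psi^2(v+\Lambda)\geq0$ gives
\[
\int\psi^2|dv|_h^2\,dV_h\leq C\Lambda\operatorname{Vol}_h(\operatorname{supp}\psi)\leq Cr^{7/2}r^{-3}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{TD}}

Since $dV_h=O(d^{-4})\,dV_{g_0}$, $\sigma_2[h]=\frac32+O(d^4)$ and $v=O(d^{7/2})$, the measure
\[
\mu=\tfrac32\,dV_g-\sigma_2[h]\,dV_h
\]
has finite total variation on $M$. Hence $\operatorname{Vol}_g(\{d>r\})$ has an expansion of the stated form, and its constant term $V$ satisfies
\begin{equation}\label{mass}
\mu(M)=\tfrac32V-I .
\end{equation}

Let $\phi_r=\theta(d/r)$, where $\theta$ is smooth and non-decreasing, $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. We apply Lemma \ref{div} to $v_j=u_j-u_*$ with test function $\phi_r$, and let $j\to\infty$. By Theorem \ref{TA}, $dv_j\to dv$ almost everywhere and boundedly on compact sets. Using \eqref{k2} on the left-hand side, we obtain
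\begin{multline*}
\int\phi_r\,d\mu-\frac14\int_J\phi_r|[du]|_g^3\,d\HH_g^3\\
=\int\Big(\big\langle vT(-A_h)-\tfrac12T(dv\otimes dv),\nabla^2\phi_r\big\rangle-\tfrac12|dv|^2\langle dv,d\phi_r\rangle\Big)dV_h .
\end{multline*}
The integrand on the right is supported in $\{r\leq d\leq2r\}$. There $A_h$, $d\phi_r$ and $\nabla^2\phi_r$ are bounded with respect to $h$, uniformly in $r$. By Lemma \ref{bdry}, the right-hand side is $O(r^{1/2})$. Letting $r\to0$ and using monotone convergence, we find that $\mathcal S(g)=4\mu(M)<\infty$. Together with \eqref{CGBh} and \eqref{mass}, this proves \eqref{CGB}.

The quantities $\chi(M)$, $\int_M|W_{g_0}|^2\,dV_{g_0}$ and $\mathcal S(g)$ do not depend on the representative $g_0$, so neither does $\widetilde V(g)$. Finally, $[du]\neq0$ at every point of $J$ and $\HH^3(N\backslash J)=0$. Hence $\mathcal S(g)=0$ if and only if $\HH^3(N)=0$.\qed

\begin{rmk}
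On a closed four-manifold one may take $h=g_0$ and $\phi\equiv1$ in the above proof. Every vanishing viscosity solution to $\sigma_2[g]=\frac32$ then satisfies \eqref{CGB}, with $\widetilde V(g)$ equal to the volume of $g$.
\end{rmk}

\end{document}
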